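\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\x{\mathbf{x}}
\def\f{\mathbf{f}}
\def\B{\mathbf{B}}
\def\I{\mathcal{I}}
\def\J{\mathcal{J}}
\def\N{\mathcal{N}}
\def\K{\mathcal{K}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Pf{\operatorname{Pf}}

\begin{document}

\title[Infinitely many travelling waves at a fixed speed]{Infinitely many travelling waves of the planar Gross-Pitaevskii equation at a fixed speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the GP (Gross-Pitaevskii) equation
$$i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0\quad\mbox{in }\R^2$$
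has infinitely many geometrically distinct finite energy travelling waves of speed $c$, for every subsonic $c$ close to $\sqrt2$ or to $0$, and for almost every $c\in(0,\sqrt2)$. In the transonic range the solutions consist of $3^n+1$ KP-I lumps, with $n$ arbitrarily large. The main ingredients are an expansion to fourth order of the interaction of distant waves, and a configuration of nested equilateral triangles which amplifies the fourth order term.
\end{abstract}
\maketitle

\section{Introduction and statement of the main result}

This paper concerns the GP equation in the plane,
\begin{equation*}
i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0,
\end{equation*}
whose Hamiltonian is the energy $E(\Psi)=\int_{\R^2}\frac12|\nabla\Psi|^2+\frac14(1-|\Psi|^2)^2$. The profile of a solution of the form $\Psi=\psi(x+ct,y)$, $c>0$, satisfies
\begin{equation}\label{TW}
ic\partial_x\psi+\Delta\psi+(1-|\psi|^2)\psi=0\quad\mbox{in }\R^2.
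\end{equation}
By a \emph{wave} we mean a nonconstant solution of \eqref{TW} with finite energy. Two waves are \emph{distinct} if they do not differ by a translation and a constant phase. Gravejat proved that there is no wave for $c\ge\sqrt2$ \cite{Gr1,Gr2}. He also proved \cite{Gr3} that for $c<\sqrt2$, after multiplication by a constant phase,
\begin{equation}\label{decay}
|\Im\psi|\le C\langle\x\rangle^{-1},\qquad|\Re\psi-1|+|\nabla\psi|\le C\langle\x\rangle^{-2}.
\end{equation}
Thus a wave has a momentum $P=\frac12\int\langle i\partial_x\psi,\psi-1\rangle$ and an action $I_c=E-cP$. The Pohozaev identity gives $cP=\frac12\int(1-|\psi|^2)^2>0$.

Jones, Putterman and Roberts \cite{JR,JPR} predicted waves at all subsonic speeds. Variational methods have confirmed this in stages. Waves with small speed were found in \cite{BS}, and waves with prescribed momentum in \cite{BGS}. Mari\c s \cite{Ma} covered all subsonic speeds in dimension at least three. In the plane, Bellazzini and Ruiz \cite{BR} obtained one wave at almost every subsonic speed. Recently Gui, Lai, Qin and Wei \cite{GLQW} obtained one wave at every subsonic speed.

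Perturbation methods apply at the two ends of the interval. For small $c$, Chiron and Pacherie \cite{CP} proved that the vortex pair is nondegenerate, and Liu and Wei \cite{LW2} constructed waves with several pairs. As $c\to\sqrt2$ the limit problem is the KP-I equation \cite{BGS0}, whose standard lump is nondegenerate \cite{LW1}. Starting from a nondegenerate lump, Liu, Wang, Wei and Yang \cite[Theorem 1.1]{LWWY} constructed a wave for every $c$ close to $\sqrt2$. Branches issuing from higher lumps were computed numerically in \cite{CS}.

In these constructions each limiting object yields a branch over an interval of speeds which depends on the object. They therefore leave open whether a \emph{single} speed can carry infinitely many waves. Our main result is that almost every subsonic speed does.

\begin{theorem}\label{main}
There are $0<c_1<c_2<\sqrt2$ and a set $\mathcal Z\subset[c_1,c_2]$ of Lebesgue measure zero such that \eqref{TW} has infinitely many distinct waves for every $c\in(0,\sqrt2)\setminus\mathcal Z$.

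Moreover, for every $c\in(0,c_1)\cup(c_2,\sqrt2)$ there is a wave $\psi_c$ with the following property. For all large $n$ there are a wave $\psi_{c,n}$ of speed $c$ and $N=3^n+1$ points $\x_j$ such that, as $n\to\infty$, we have $\min_{i\ne j}|\x_i-\x_j|\to\infty$ and
\begin{equation}\label{copies}
\begin{gathered}
E(\psi_{c,n})-NE(\psi_c)\to0,\\
\Big\|1-|\psi_{c,n}|^2-\sum_j(1-|\psi_c|^2)(\cdot-\x_j)\Big\|_{L^2\cap L^\infty}\to0.
\end{gathered}
\end{equation}
For $c<c_1$, $\psi_c$ is the vortex pair. For $c>c_2$, $\psi_c$ has no zeros and is modelled on the KP-I lump: uniformly, as $\tau=2-c^2\to0$,
$$\tau^{-1}(1-|\psi_c|^2)(x/\sqrt\tau,y/\tau)\to2\partial_x^2\log(x^2+y^2/2+3).$$
\end{theorem}

\begin{remark}
We expect that $\mathcal Z$ can be taken empty, but we do not prove this. The set $\mathcal Z$ enters only in Section 5.3, in the search for one suitable wave to be copied.
\end{remark}

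\begin{remark}
The waves $\psi_{c,n}$ have no counterpart in the KP-I equation. By \cite{LWY}, its lump type solutions are made of a triangular number of lumps, and $3^n+1$ is not triangular for $n\ge4$.
\end{remark}

Let us describe the idea. In a suitable complex coordinate, distant copies of a wave interact through a multiple of $\Re\sum_{j<l}(z_j-z_l)^{-2}$. Equilateral triangles of every size $L$ are critical points of this function. This fact goes back to \cite{AMM}, and appears for KP-I lumps in \cite{GPS}. For the GP equation a triangle has a residual energy of order $L^{-4}$, which we compute.

Now put three such triangles at the vertices of a much larger triangle, and let the small ones adjust their size. An energy which decays with exponent $\beta$ in the size of the small triangles becomes one which decays with exponent $5\beta/(\beta+3)$ in the size of the large one. Under iteration the exponent decreases to $2$. After $n$ steps the structure is so stiff that it balances the attraction of one additional copy while all distances are still very large. In fact $N\le(\log L)^3$, so estimates which are polynomial in $N$ suffice. The small parameter is $1/n$, and the speed stays fixed.

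The paper is organized as follows. In Section 2 we set up the problem and state a general gluing theorem. In Section 3 we expand the interaction energy. In Section 4 we solve the reduced problem. In Section 5 we find waves to which the gluing theorem applies, and prove Theorem \ref{main}.

\medskip
\begin{center}{\bf Notation}\end{center}

We write $\x=(x,y)$, $\langle\x\rangle=(1+|\x|^2)^{1/2}$, $\langle a,b\rangle=\Re(a\bar b)$ and $\omega=e^{2\pi i/3}$. Constants may depend on the speed and on the wave being copied, but never on $n$. The relation $a\asymp b$ means $a/C\le b\le Ca$. The symbol $O^*(L^{-\alpha})$ means $O(L^{-\alpha+\eta})$ for every $\eta>0$.

\section{The functional setting and the reduction around one wave}

In this section we turn \eqref{TW} into a polynomial variational problem on a Hilbert space, in which waves can be superposed by addition.

\subsection{A polynomial functional}
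Put $\kappa=c/\sqrt{4+c^2}$, $k=(\kappa,0)$ and $\varrho=\sqrt{1-|k|^2}$, so that $c=2\kappa/\varrho$. Then $\psi$ solves \eqref{TW} if and only if $u=\varrho e^{ik\cdot\x}\psi(\varrho\x)$ solves $\Delta u+(1-|u|^2)u=0$. By rotating the plane we may allow any $k$ with $0<|k|<1/\sqrt3$. We write
$$u=e^{i(k\cdot\x+\varphi)}(\varrho+g),\qquad w=(g,\varphi)\in Y:=H^1(\R^2;\C)\times\{\varphi:\nabla\varphi\in H^2\},$$
with $\varphi$ real and taken modulo constants. Set
$$U=Dw=(g,\nabla g,\nabla\varphi)\in\R^8,\qquad\bar U_k=(\varrho,0,k).$$
The energy density of $u$ is $\mathcal L(\bar U_k+U)$, where $\mathcal L(h,h',p)=\frac12|h'+iph|^2+\frac14(1-|h|^2)^2$. Define
\begin{align*}
\I_k(w)&=\int\mathcal L(\bar U_k+U)-\mathcal L(\bar U_k)-\mathcal L'(\bar U_k)U\\
&=\int\tfrac12\mathcal L''(\bar U_k)(U,U)+\N(U).
\end{align*}
Here $\N=\N_3+\N_4$ is the sum of a cubic and a quartic form, and is at most linear in $\nabla g$. Hence $\I_k$ is a continuous polynomial on $Y$. We write $\N'''$ for $\N'''(0)$. Expanding the integrand gives
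\begin{equation}\label{II}
\I_k(w)=\varrho^2I_c(\psi),
\end{equation}
where the momentum of $e^{i\varphi}(1+g)$ is $\frac12\int\langle i\partial_xg,g\rangle+(1-|1+g|^2)\partial_x\varphi$. It also gives, with $b=\bar U_{k+V}-\bar U_k$,
\begin{equation}\label{Ik}
\I_{k+V}(w)=\I_k(w)+\int\N'(U)b+\tfrac12\N_4''(U)(b,b).
\end{equation}

For $\chi\in H^3$, the \emph{gauge transformation} $(\varrho+g,\varphi)\mapsto(e^{-i\chi}(\varrho+g),\varphi+\chi)$ changes neither $u$ nor $\I_k$. Conversely, suppose two elements of $Y$ give the same $u$ up to a constant phase. The difference $\chi$ of their phases, with a suitable constant, is Lipschitz and satisfies $e^{i\chi}-1\in L^2$. So $\chi\in2\pi\mathbb Z+H^3$, and the two elements are gauge equivalent. If they are close, then $\chi$ can be taken small. For a large integer $K$ we fix the gauge by
$$X=\{w\in Y:\Im g=-K\Delta\varphi\}.$$
With $a=\Re g$ and $\vartheta=\varphi+\Im g/\varrho$, the quadratic part of $\I_k$ is half of
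\begin{equation}\label{norm}
\int|\nabla a|^2+2\varrho^2a^2+\varrho^2|\nabla\vartheta|^2+4\varrho a\,k\cdot\nabla\vartheta .
\end{equation}
Since $2|k|^2<\varrho^2$, this is the square of an equivalent norm on $X$, which we use from now on.

Call $w\in X$ \emph{admissible} if $\sup_Q\|\Re g\|_{L^2(Q)}<\e_0\sqrt K$, where $Q$ runs over the squares of side $\sqrt K$. For a small absolute constant $\e_0$, the Sobolev inequality on $Q$ then gives $-K\Delta+\varrho+\Re g\ge\frac12(-K\Delta+\varrho)$. So this operator is an isomorphism from $H^3$ to $H^1$, which means that the tangent space of the gauge orbit at $w$ is a complement of $X$. This has two consequences. An admissible critical point of $\I_k|_X$ is critical on $Y$, and so solves \eqref{TW}. A point of $Y$ near an admissible $w$ is moved into $X$ by a unique small gauge transformation, uniformly for bounded $w$.

\begin{lemma}\label{gauge}
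Every wave is represented by an admissible $w\in X$ if $K$ is large enough.
\end{lemma}

\begin{proof}
Let $v=\varrho\psi(\varrho\,\cdot)$ and $g=e^{-i\varphi}v-\varrho$. The gauge condition reads
$$\varphi=(\varrho-K\Delta)^{-1}\big[\Im(e^{-i\varphi}(v-\varrho))+\varrho(\varphi-\sin\varphi)\big].$$
The resolvent is uniformly bounded on $L^p$. It has norm $O(K^{-1/4})$ from $L^{4/3}$ to $L^2$, from $L^2$ to $L^4$, and from $L^4$ to $L^\infty$. By \eqref{decay}, $v-\varrho\in L^4$ and $\nabla v\in L^2$. So for large $K$ the right hand side is an $L^4$ contraction of the set
$$\{\|\varphi\|_4+\|\nabla\varphi\|_2+K^{1/4}\|\varphi\|_\infty\le C\}.$$
The fixed point has $\nabla\varphi\in H^2$. Finally, $|\Re g|\le|\Re v-\varrho|+C\varphi^2+|\varphi\Im v|$ is bounded in $L^2$ independently of $K$.
\end{proof}

\subsection{The reduction}
Let $w_*\in X$ be admissible and represent a wave. On $X$, the Hessian $\I_k''(w_*)$ is the identity plus a compact operator. A \emph{reduction} at $w_*$ is a linear map $\ell=(\ell',\ell''):X\to\R^2\times\R^m$ of the form $\ell(w)=\int Z\,Dw$, with $Z\in\Delta^4C_c^\infty$, such that $\I_k''(w_*)+\ell^*\ell$ and the $2\times2$ matrix $\ell'(\nabla w_*)$ are invertible. These conditions are open in $(w_*,k)$.

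Reductions exist, with $m+2=\dim\ker\I_k''(w_*)$. Indeed, functionals of this form separate the points of $X$. So we may take $\ell$ bijective on the kernel, with $\ell''(\nabla w_*)=0$, and then multiply it by a small number. We say that the wave is \emph{nondegenerate} if the kernel has dimension $2$, and then we take $m=0$.

For $s\in\R^m$ let $\Lambda(w,s)=\ell(w-w_*)-(0,s)$. By the implicit function theorem, for small $s$ and nearby $k$ the functional $\I_k+\frac12|\Lambda(\cdot,s)|^2$ has a unique critical point $w(s,k)$ near $w_*$. This point and the critical value $\phi(s,k)$ are analytic. We omit $k$ when it has its given value.

If $\nabla_s\phi=0$, then the last $m$ components of $\Lambda$ vanish. Translation invariance gives $\Lambda\cdot\ell(\nabla w)=0$, so $\Lambda=0$ and $w(s,k)$ is a wave. Conversely, every critical point of $\I_k$ near $w_*$ has a translate with $\Lambda=0$ for some $s$, and so it arises in this way.

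The function $U=Dw(s,k)$ satisfies
\begin{equation}\label{conv}
U=-\K\f,\qquad\f=\N'(U)+\Lambda\cdot Z,
\end{equation}
where $\K\f=Dv$ and $v\in X$ represents the functional $\int\f\cdot D(\cdot)$. Completing the square in \eqref{norm}, we find that $\K$ is the Fourier multiplier
$$\widehat\K=\frac{e(\xi)e(-\xi)^T}{p(\xi)}+\frac{e_0(\xi)e_0(-\xi)^T}{2\varrho^2+|\xi|^2},\qquad p=\varrho^2|\xi|^2-\frac{4\varrho^2(k\cdot\xi)^2}{2\varrho^2+|\xi|^2}.$$
The vectors $e$ and $e_0$ are smooth symbols of order one. We have $e=i\B\xi+O(|\xi|^2)$ with $\B=\nabla_k\bar U_k$, and $e_0(0)=\mathbf e$ is the unit vector in the direction of $\Re g$. In particular $|\partial^\alpha\widehat\K|\le C_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$.

\begin{lemma}\label{dec}
We have $|\partial^\alpha U|\le C_\alpha\langle\x\rangle^{-2-|\alpha|}$ for all $\alpha$. The same holds for the derivatives of $U$ in $(s,k)$.
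\end{lemma}

\begin{proof}
The argument is uniform for $(s,k)$ in a compact complex neighbourhood, so the second claim follows from Cauchy's estimates. Since $\N$ is at most linear in $\nabla g$, the system \eqref{conv} is semilinear and subcritical. The usual bootstrap gives $U\in H^\infty$. Thus $U\to0$ at infinity, and $|\f|\le C|U|^2$ outside a compact set.

The Calder\'on-Zygmund operator $\K$ is bounded on $L^q$ with $A_q$ weights \cite[Chapter V]{St}. We use the weights $\min(\langle\x\rangle,R)^{\sigma q}$ with $0<\sigma<2-2/q$, absorb the quadratic term, and let $R\to\infty$. This gives $\langle\x\rangle^\sigma U\in L^q$. Taking $q$ large and interpolating, we obtain for $t=0$ the estimate
$$|\partial^\alpha U|\le C_\alpha\langle\x\rangle^{-7/4-\min(|\alpha|,t)}\quad\mbox{for all }\alpha.$$
In particular $\f\in L^1$. Assume this estimate for some $t$. Given $\x$, split $\f$ by a cutoff $\chi$ equal to $1$ on $B_{|\x|/4}$ and supported in $B_{|\x|/2}$. Then
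\begin{align*}
|\partial^\alpha U(\x)|&\le C|\x|^{-2-|\alpha|}\|\f\|_1+C\|\partial^\alpha((1-\chi)\f)\|_{H^2}\\
&\le C|\x|^{-2-|\alpha|}+C|\x|^{-5/2-\min(|\alpha|,t)}.
\end{align*}
So the estimate holds for $t+\frac12$, and hence for all $t$. The last display then proves the lemma.
\end{proof}

\subsection{The far field and the gluing theorem}
Let $k=(\kappa,0)$, and set
$$A_1=1-3\kappa^2,\quad A_2=1-\kappa^2,\quad A=\operatorname{diag}(A_1,A_2),\quad J=\sqrt{A_1A_2}.$$
We identify a point of the plane with $z=x/\sqrt{A_1}+iy/\sqrt{A_2}$. Near $\xi=0$,
$$p=p_2+\kappa^2A_2^{-1}\xi_1^2|\xi|^2+O(|\xi|^6),\qquad p_2=\xi\cdot A\xi.$$
By \eqref{Ik}, $\B^T\hat\f(0)=\nabla_k\phi$. Therefore $\widehat U=\widehat{U^0}+O(|\xi|)$, where $U^0$ is the homogeneous distribution
\begin{equation}\label{U0}
\begin{gathered}
U^0=\B\,\mathrm{p.v.}\nabla\Theta-\Big(\frac12\B A^{-1}\nabla_k\phi+\frac{\mathbf e\cdot\hat\f(0)}{2\varrho^2}\mathbf e\Big)\delta_0,\\
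\Theta=-\Re\frac{d(s)}z,\qquad2\pi Jd(s)=\frac{\partial_{k_1}\phi}{\sqrt{A_1}}+i\frac{\partial_{k_2}\phi}{\sqrt{A_2}}.
\end{gathered}
\end{equation}
Principal values and Hadamard finite parts $\Pf$ are always taken over discs in the variable $z$. We have used that $\xi\xi^T/p_2$ has angular mean $\frac12A^{-1}$.

By Lemma \ref{dec}, the remainder estimates here can be differentiated. So $U=U^0+O(|\x|^{-3})$ and $\f=\f^0+O(|\x|^{-5})$ at infinity, where $\f^0=\N_3'(\B\nabla\Theta)$. It follows that for every $\eta>0$,
\begin{equation}\label{fhat}
\hat\f=(\mbox{a polynomial of degree }2)+\widehat{\Pf\f^0}+O(|\xi|^{3-\eta}).
\end{equation}

Next differentiate \eqref{II} in $\kappa$ at fixed $w=w_*$. Since $I_c$ is stationary at $\psi$ and $dc/d\kappa=2\varrho^{-3}$, we get
\begin{equation}\label{nu}
\partial_{k_1}\phi(0)=-8\pi\kappa\sqrt{A_1/A_2}\;\nu,\qquad\nu:=\frac{cE+(2-c^2/2)P}{4\pi c\sqrt{1-c^2/2}}>0 .
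\end{equation}
In particular $d(0)\neq0$. This recovers the known formula for the dipole coefficient \cite{JPR,Gr4}.

We call the wave, with its reduction, \emph{regular} if there are $C,M>0$ and an analytic branch $s(k)$ of critical points of $\phi(\cdot,k)$ through $s=0$ such that, locally in $(s,k)$,
\begin{equation}\label{reg}
|s-s(k)|^M+|\nabla_k\phi(s,k)-\nabla\Pi(k)|\le C|\nabla_s\phi(s,k)|,
\end{equation}
where $\Pi(k)=\phi(s(k),k)$. The branch is then locally unique. By rotation invariance $\Pi$ is a function of $\kappa=|k|$, and $d:=d(0)$ is real. Along the branch, $\nu$ is an analytic function of $\kappa$.

We call a regular wave \emph{essential} if, for small balls $B$ centred at $0$, the set $\{s\in B:\phi(s)<\phi(0)\}$ is empty or disconnected. Equivalently, the critical group of $\phi$ at $0$ is nonzero in degree $0$ or $1$. A nondegenerate wave is regular and essential.

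\begin{theorem}\label{glue}
Let $\psi_c$ be a regular and essential wave of speed $c\in(0,\sqrt2)$. Assume that
\begin{equation}\label{NR}
\nu\ne1\qquad\mbox{or}\qquad\frac d{d\kappa}(\kappa^2\nu)\ne0 .
\end{equation}
Then for all large $n$ there are a wave $\psi_{c,n}$ of speed $c$ and $3^n+1$ points, with mutual distances tending to infinity, for which \eqref{copies} holds.
\end{theorem}

\section{The interaction of distant waves}

In this section we superpose $N$ waves of the same speed, taken from a fixed finite collection. The centres $z_j$ and the parameters $s_j$ satisfy
$$L:=\min_{j\ne l}|z_j-z_l|\gg1,\qquad N\le(\log L)^3,\qquad|s_j|\le s_0\ll1.$$
Powers of $N$ are thus absorbed in $O^*$.

We first centre each wave. The function $e(-\xi)\cdot\hat\f(\xi)$ equals $-i\xi\cdot\nabla_k\phi$, plus a real quadratic form, plus smaller terms. Translating $w(s)$ by $\sigma$ adds $-(\sigma\cdot\xi)(\xi\cdot\nabla_k\phi)$ to this form. Since $\nabla_k\phi\ne0$, there is a unique $\sigma=\sigma(s)$ which makes the form a multiple of $p_2$. Put
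$$\tilde z_j=z_j+\sigma(s_j),\qquad w_j=w(s_j)(\cdot-\tilde z_j),\qquad w_0=\sum w_j,$$
and let $U_j$, $\f_j$ correspond to $w_j$. Let $\Theta_j$, $U_j^0$, $\f_j^0$ be the far fields centred at $z_j$, and let $V_j=\sum_{l\ne j}\nabla\Theta_l(z_j)$. We consider
$$\J(w)=\I_k(w)+\frac12\sum_j|\Lambda_j|^2,\qquad\Lambda_j=\Lambda(w(\cdot+\tilde z_j),s_j).$$
Finally, let $\mathcal C(V)=-(k\cdot V)|V|^2$ be the cubic part in $V$ of
$$\mathcal L(\bar U_{k+V})=\tfrac12|k+V|^2-\tfrac14|k+V|^4.$$
Since $\mathcal L'(\bar U_k)\mathbf e=0$ for all $k$, we have
\begin{equation}\label{cub}
\N_3(\B V)=\mathcal C(V),\qquad\nabla_k^2\bar U_k(V,V)=-\frac{\N'''(\mathbf e,\B V,\B V)}{2\varrho^2}\,\mathbf e .
\end{equation}

\begin{proposition}\label{exp}
The functional $\J$ has a locally unique critical point $w_0+O^*(L^{-2})$, at which its Hessian is invertible. Let $\Phi(z,s)$ be the critical value. Critical points of $\Phi$ give waves, and
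\begin{equation}\label{Phi}
\begin{split}
\Phi={}&\sum_j\phi(s_j)+2\pi J\Re\sum_{j<l}\frac{d(s_j)d(s_l)}{(z_j-z_l)^2}\\
&+\frac12\sum_j\nabla_k^2\phi(s_j)(V_j,V_j)+H+O^*(L^{-5}).
\end{split}
\end{equation}
Here, with $\Theta=\sum\Theta_j$ and some smooth coefficients $C(s_j,s_l)$,
\begin{equation}\label{H}
\begin{split}
H={}&\Pf\int\Big(\mathcal C(\nabla\Theta)+\frac{\kappa^2}{2A_2}|\nabla\partial_x\Theta|^2\Big)dxdy\\
&-\frac12\sum_j\mathcal C'(V_j)A^{-1}\nabla_k\phi(s_j)+\Re\sum_{j<l}\frac{C(s_j,s_l)}{(z_j-z_l)^4}.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
By the choice of $Z$ we have $\ell(w_l(\cdot+\tilde z_j))=O(L^{-10})$ for $l\ne j$. We drop such terms without comment.

\emph{Step 1. The linear problem.} Let $1+T_j$ be the Hessian of $\I_k+\frac12|\Lambda_j|^2$ at $w_j$. It is invertible, and $\J''(w_0)=1+\sum T_j+O^*(L^{-2})$. The coefficients of $T_j$ are bounded in $L^2$, and they are $O(L^{-2})$ outside the disc $|z-z_j|<L/4$. Between two such discs the kernel of $\K$ is $O(L^{-2})$. Hence $\|T_jT_l\|=O(L^{-2})$ for $j\ne l$. Since
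$$\Big(1+\sum T_j\Big)\Big(1-\sum T_l(1+T_l)^{-1}\Big)=1-\sum_{j\ne l}T_jT_l(1+T_l)^{-1},$$
the self-adjoint operator $\J''(w_0)$ has an inverse of norm $O(N)$.

\emph{Step 2. The correction.} On the $j$-th disc,
$$\sum_{l\ne j}U_l=\B V_j+\langle z-z_j\rangle O^*(L^{-3}).$$
Outside the discs, $|U_j||U_l|$ has $L^2$ norm $O(L^{-3})$. So
$$\J'(w_0)=\sum R_j+O^*(L^{-3}),\qquad R_jv=\int\N''(U_j)(\B V_j,Dv).$$
The derivatives of $\J$ near $w_0$ are bounded by powers of $N$, so the contraction principle gives the critical point. By \eqref{Ik}, the translate $\dot w_j$ of $V_j\cdot\nabla_kw(s_j)$ solves $(1+T_j)\dot w_j=-R_j$. By Lemma \ref{dec}, $T_l\dot w_j=O^*(L^{-4})$ for $l\ne j$. Thus the critical point is $w_0+\sum\dot w_j+O^*(L^{-3})$, and
\begin{equation}\label{e1}
\Phi=\J(w_0)+\frac12\sum R_j\dot w_j+O^*(L^{-5}).
\end{equation}
The critical point is admissible. At a critical point of $\Phi$, the derivative in $s_j$ at fixed $\tilde z_j$ shows that the last $m$ components of $\Lambda_j$ vanish. The derivative in $\tilde z_j$ is $\Lambda_j\cdot\ell(\nabla w(\cdot+\tilde z_j))$, so $\Lambda_j=0$. We therefore have a wave.

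\emph{Step 3. The value $\J(w_0)$.} Expand $\N(\sum U_j)$ into monomials. For each pair $j<l$, the equation of $w_l$ cancels the quadratic cross term against $\int\N'(U_l)U_j$. In the quartic terms containing exactly two factors $U_j$, we freeze the other factors on the $j$-th disc, as in Step 2. Terms with four different indices are $O^*(L^{-6})$. This gives
\begin{equation}\label{e2}
\begin{split}
\J(w_0)={}&\sum\phi(s_j)+\sum_{j<l}\int\f_j\cdot U_l+\sum_{i<j<l}\int\N'''(U_i,U_j,U_l)\\
&+\frac12\sum_j\int\N_4''(U_j)(\B V_j,\B V_j)+O^*(L^{-5}).
\end{split}
\end{equation}
In the triple terms we may replace $U$ by $U^0$, at a cost $O^*(L^{-5})$. Indeed, on the $j$-th disc the product of the other two factors is smooth at scale $L$ and of size $L^{-4}$, while $U_j-U_j^0$ has Fourier transform $O(|\xi|)$. Outside the discs we use $U_j-U_j^0=O(|z-z_j|^{-3})$.

The pair term is a function of $z_j-z_l$. Its Fourier transform is $-\hat\f_j(-\xi)\cdot\widehat\K(\xi)\hat\f_l(\xi)$, with both centres moved to the origin. This is rapidly decreasing, and smooth away from $0$. We expand it at $0$ using \eqref{fhat}. The remainder contributes $O^*(L^{-5})$, and polynomials contribute nothing. The other terms are the following.
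\begin{itemize}
\item The term of degree $0$ gives $2\pi J\Re\big(d(s_j)d(s_l)(z_j-z_l)^{-2}\big)$.
\item The term of degree $1$ is a polynomial, by the choice of $\sigma$.
\item A quartic polynomial divided by $p_2$ gives $\Re\big(C(z_j-z_l)^{-4}\big)$.
\item The quartic term of $p$ gives $\kappa^2A_2^{-1}\int\nabla\partial_x\Theta_j\cdot\nabla\partial_x\Theta_l$, in the sense of distributions. This differs from the finite part by a term of the previous type.
\item The terms containing $\f^0$ give $\Pf\int(\f_j^0\cdot U_l^0+\f_l^0\cdot U_j^0)$.
\end{itemize}
No logarithms occur in these finite parts, because $\Theta_l$ is harmonic in $z$ near $z_j$.

\emph{Step 4. Collecting terms.} By \eqref{U0} and \eqref{cub}, the last item and the triple terms add up to
$$\Pf\int\mathcal C(\nabla\Theta)-\frac12\sum\mathcal C'(V_j)A^{-1}\nabla_k\phi(s_j)+\frac12\sum\hat\f_j(0)\cdot\nabla_k^2\bar U_k(V_j,V_j).$$
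Here we used that terms involving a single $\Theta_j$ have finite part zero. On the other hand, \eqref{Ik} gives
$$\nabla_k^2\phi(s_j)(V_j,V_j)=R_j\dot w_j+\int\N_4''(U_j)(\B V_j,\B V_j)+\hat\f_j(0)\cdot\nabla_k^2\bar U_k(V_j,V_j).$$
Together with \eqref{e1} and \eqref{e2}, this proves \eqref{Phi}.
\end{proof}

Call a displacement $h=(h_j)$ of the centres \emph{Lipschitz} if $|h_j-h_l|\le C|z_j-z_l|$ for all $j,l$.

\begin{lemma}\label{diff}
Let $h$ be Lipschitz and $|\varsigma|\le1$. Every derivative of $t\mapsto\Phi(z+th,s+t\varsigma)$ at $t=0$ is bounded by a power of $N$. Consequently an expansion of $\Phi$ with remainder $O^*(L^{-\alpha})$, whose explicit terms obey such bounds, can be differentiated any number of times along these lines with the same remainder.
\end{lemma}

\begin{proof}
Extend $h$ to a vector field which has bounded derivatives of all positive orders and equals $h_j$ near the support of $Z(\cdot-\tilde z_j)$. We obtain diffeomorphisms of the plane, equal to the identity at $t=0$, which translate these supports along $\tilde z_j(t)$. Pull back the unknowns $\Re g$ and $\varphi$ by them. Then $\J$ becomes a polynomial on $X$ whose coefficients are smooth in $t$ with bounded derivatives. The implicit function theorem and Step 1 above give the first claim. For the second, apply to the remainder $G$ the interpolation inequality
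$$|G^{(i)}(0)|\le C\big(\rho^{-i}\sup|G|+\rho^{q-i}\sup|G^{(q)}|\big)$$
on $|t|\le\rho=L^{-\eta}$, with $q$ large.
\end{proof}

From now until the end of Section 4, all the waves are copies of the wave in Theorem \ref{glue}. Let $W=\sum_{j<l}(z_j-z_l)^{-2}$. For a configuration $T$ of three centres, taken in isolation and with all $s_j=0$, set
$$F(T)=\frac12\sum_{j\in T}\nabla^2\Pi(V_j,V_j)+H .$$
This is a smooth function, homogeneous of degree $-4$.

\begin{proposition}\label{force}
There is $\gamma>0$ with the following property. Suppose the centres form one single point and a number of nearly equilateral triangles $T$, and that these groups are at distance at least $L^{4/3}$ from each other. If $\nabla_s\Phi=0$, then $|s_j|\le L^{-\gamma}$ for all $j$, and for every Lipschitz displacement $h$,
$$\partial_h\Phi=\partial_h\Big(2\pi Jd^2\Re W+\sum_TF(T)\Big)+O(L^{-4-\gamma}).$$
\end{proposition}

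\begin{proof}
The second line of \eqref{Phi} is a sum of terms involving two or three centres. A term whose centres have diameter $R$ is $O(L^{-2}R^{-2}\log R)$. So we may keep only the terms internal to the triangles, with a remainder $O^*(L^{-14/3})$. By Lemma \ref{diff} this expansion can be differentiated.

The dipole sum in \eqref{Phi} equals $\frac12\sum\nabla_k\phi(s_j)\cdot V_j$, a quadratic form in the vectors $\nabla_k\phi(s_j)$. Hence
$$\nabla_{s_j}\Phi=\nabla_s\phi(s_j,k+V_j)+O^*(L^{-4}).$$
If this vanishes, then \eqref{reg} gives $|s_j|\le L^{-2\gamma}$ for a small $\gamma>0$. It also gives
$$\nabla_k\phi(s_j)=\nabla\Pi(k)+\big(\nabla^2\Pi(k)-\nabla_k^2\phi(0)\big)V_j+O^*(L^{-2-2\gamma}).$$
Insert this into the derivative of the dipole sum, taken at fixed $s$. The result is
$$\partial_h(2\pi Jd^2\Re W)+\sum_j\big(\nabla^2\Pi-\nabla_k^2\phi(0)\big)(V_j,\partial_hV_j)+O^*(L^{-4-2\gamma}).$$
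The second term here converts $\nabla_k^2\phi$ into $\nabla^2\Pi$ in the derivative of \eqref{Phi}. In all terms of degree $-4$ we may set $s=0$, with the same error.
\end{proof}

\begin{lemma}\label{tri}
For the triangle $z_j=\la\omega^j$ with $\theta=\arg\la$, and with $\mu=A_1^{-1}-A_2^{-1}>0$,
$$F=\frac{d^2\,\Pi'(\kappa)}{12A_1|\la|^4}\left[\frac{(\kappa^2\nu)'}{\kappa^2\nu}+6\kappa\mu\Big(1-\frac1\nu\Big)\cos6\theta\right].$$
\end{lemma}

\begin{proof}
Let $\Omega=\sqrt{A_1}\,\partial_x\Theta-i\sqrt{A_2}\,\partial_y\Theta=d\sum(z-z_j)^{-2}$. We have
\begin{equation}\label{sums}
\sum_{l\ne j}(z_j-z_l)^{-q}=2\cdot3^{-q/2}\cos(q\pi/6)\,z_j^{-q}.
\end{equation}
Hence, with $t=z-z_j$,
$$\Omega=d\big(t^{-2}+\tfrac13z_j^{-2}-\tfrac13z_j^{-4}t^2+\tfrac49z_j^{-5}t^3+\cdots\big).$$
Each part of $F$ is invariant under $\la\mapsto\omega\la$, so only angular frequencies divisible by $3$ survive. This removes the last sum in \eqref{H} and the integral of $|\Omega|^2\Re\Omega$. By Stokes' formula, $\Pf\int|\Omega'|^2=0$. What remains of the integrand in \eqref{H} is
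$$\Re\Big(-\frac{\kappa\mu}{4\sqrt{A_1}}\Omega^3+\frac{\kappa^2\mu}{4J^2}(\Omega')^2\Big).$$
For a rational function $G=O(z^{-4})$, Stokes' formula gives $\Pf\int G\,dxdy=-\pi J\sum\bar z_j\operatorname{Res}_{z_j}G$. The residues of $\Omega^3$ and $(\Omega')^2$ are $\frac43d^3z_j^{-5}$ and $-\frac{16}3d^2z_j^{-5}$. By \eqref{U0} and \eqref{nu},
$$d=\frac{\Pi'}{2\pi J\sqrt{A_1}}=-\frac{4\kappa\nu\sqrt{A_1}}{J^2}.$$
So the integral equals
$$\pi J\kappa\mu\Big(\frac{d^3}{\sqrt{A_1}}+\frac{4\kappa d^2}{J^2}\Big)\frac{\cos6\theta}{|\la|^4}=\frac{\kappa\mu d^2\Pi'}{2A_1}\Big(1-\frac1\nu\Big)\frac{\cos6\theta}{|\la|^4}.$$
The other terms of $F$ are
$$\sum_j\frac12\Big(\Pi''V_{j,1}^2+\frac{\Pi'}\kappa V_{j,2}^2\Big)+\frac{\kappa\Pi'}{2A_1}\big(3V_{j,1}^2+V_{j,2}^2\big).$$
Since $\sum_jV_{j,i}^2=d^2/(6A_i|\la|^4)$, they add up to
$$\frac{d^2\Pi'}{12A_1|\la|^4}\Big(\frac{\Pi''}{\Pi'}+\frac1\kappa+\frac{3\kappa}{A_1}-\frac\kappa{A_2}\Big).$$
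The bracket is the logarithmic derivative of $\kappa\Pi'\sqrt{A_2/A_1}=-8\pi\kappa^2\nu$.
\end{proof}

\section{Nested triangles and proof of Theorem \ref{glue}}

In this section we find a critical point of $\Phi$. We begin with the topological tool.

A \emph{box} is a product of closed Euclidean balls, each carrying a sign. A vector at a point of the box is \emph{transversal} if, on each factor where the point lies on the boundary, it points strictly outward or strictly inward according to that sign. Let $B\subset\R^m$ be a small closed ball in which $0$ is the only critical point of $\phi$.

\begin{lemma}\label{box}
There is $\e_1>0$, independent of $N$, with the following property. Let $Q_1,\dots,Q_p$ be boxes. Let $\Phi(s,y_1,\dots,y_p)$ be smooth near $B^N\times Q_1\times\dots\times Q_p$, with $|\nabla_{s_j}\Phi-\nabla\phi(s_j)|\le\e_1$ for all $j$. Suppose that whenever $y_i\in\partial Q_i$ and the derivatives in $s,y_1,\dots,y_{i-1}$ vanish, there is a transversal vector $\mathcal Y$ with $\nabla_{y_i}\Phi\cdot\mathcal Y<0$. Then $\Phi$ has a critical point.
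\end{lemma}

\begin{proof}
Suppose not. At every point there is a vector which decreases $\Phi$, has $s$-component $-\nabla_s\Phi$, and is transversal on every box. To find it, consider the first group of variables in which the gradient is nonzero. If this is $y_i$, use there the given $\mathcal Y$, or $-\nabla_{y_i}\Phi$ at an interior point. On all the other boxes use a small multiple of the radial field $\pm y$. These conditions are open and convex, so a partition of unity gives a smooth vector field satisfying them. Its invariant set in the product is empty.

Deform this field linearly to $(-\nabla\phi(s_j),\pm y)$. By compactness, if $\e_1$ is small, an entire solution of $|\dot s+\nabla\phi(s)|\le\e_1$ in $B$ cannot touch $\partial B$. Together with transversality, this shows that the product remains an isolating neighbourhood. So the Conley index \cite{Co} is a suspension of the $N$-fold smash product of the index of $0$ for $-\nabla\phi$. The homology of the latter is given by the critical groups \cite{Ch}, and is nonzero modulo $2$ since the wave is essential. This is a contradiction.
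\end{proof}

For each box the condition $<0$ may be replaced by $>0$, by reversing its signs. For a product of intervals it suffices that each partial derivative has fixed opposite signs on the two corresponding faces. The closeness of $\nabla_{s_j}\Phi$ to $\nabla\phi(s_j)$ will hold by Lemma \ref{diff}.

In checking the other conditions we may divide $\Phi$ by a nonzero constant and replace $z$ by $iz$. By Lemma \ref{tri} and \eqref{NR}, the function in Proposition \ref{force} then becomes $\iota\Re W+\sum F(T)$ with $\iota=\pm1$, where on equilateral triangles
$$F=|\la|^{-4}f(\theta),\qquad f=a+b\cos6\theta,\qquad a,b\ge0,\quad a+b>0.$$

\subsection{The configuration}
A \emph{node} is a word $v$ in the letters $0,1,2$, of length $|v|\le n-1$. The root is the empty word $o$, the parent of $v$ is $v'$, and the \emph{leaves} are the nodes of length $n-1$. Put $D_v=3^{n-1-|v|}$. The function
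$$G(\xi)=\sum_i(\xi-\omega^i)^{-2}=\frac{3\xi(\xi^3+2)}{(\xi^3-1)^2}$$
has nondegenerate critical points at the roots of $\xi^6+7\xi^3+1$. At the two real roots, where $\xi^3=(-7\pm3\sqrt5)/2$, it takes values of opposite signs. Let $\xi_*$ be the one with $\iota G(\xi_*)<0$. Define
$$z_o=0,\qquad z_{vi}=z_v+\la_v(\omega^i+\zeta_v\omega^{2i}),\qquad z_*=\la_o(\xi_*+\zeta_*).$$
The centres are $z_*$ and the $3^n$ points indexed by words of length $n$. The complex numbers $\la_v=e^{r_v+i\theta_v}$, $\zeta_v$ and $\zeta_*$ are local coordinates on configurations modulo translation.

We shall see that $\iota W$ is close to the sum of the monomials
$$m_o=\iota D_oG(\xi_*)\la_o^{-2},\qquad m_{vi}=\tfrac49\iota D_v^2\omega^i\la_{vi}^3\la_v^{-5}.$$
Applying $2\la_v\partial_{\la_v}=\partial_{r_v}-i\partial_{\theta_v}$ to the model function
$$\Re\sum_vm_v+\sum_{\rm leaves}|\la_v|^{-4}f(\theta_v)$$
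gives
$$\mathcal E_v=\begin{cases}-2m_o-5\sum_im_i&\mbox{at the root},\\3m_v-|\la_v|^{-4}(4f+if')(\theta_v)&\mbox{at a leaf},\\3m_v-5\sum_im_{vi}&\mbox{otherwise}.\end{cases}$$

Call $\la$ \emph{balanced} if $|m_v|\asymp|m_{v'}|$ for all $v\ne o$, and $|m_v|\asymp|\la_v|^{-4}$ at the leaves. Let
$$T_v=D_v^2\la_v^{-2},\qquad\rho_v=|m_v/T_v|,\qquad q_v=|\la_v/\la_{v'}|.$$
For balanced $\la$ we have
\begin{equation}\label{scales}
\rho_o\asymp3^{-n},\qquad\rho_v=4q_v^5,\qquad q_v^3\asymp\rho_{v'} .
\end{equation}
Thus $\rho_v\asymp\rho_{v'}^{5/3}$, while $\rho_v\asymp|\la_v|^{-2}$ at the leaves. For large $n$ and small $\zeta$ it follows that $\log L\ge(5/3)^n$. Hence $N\le(\log L)^3$, and $C^n=L^{o(1)}$ for every $C$. So $|m_v|=L^{-4+o(1)}$ for all $v$, the leaves have size $L^{1+o(1)}$, and their parents have size $L^{7/5+o(1)}$. Therefore Proposition \ref{force} applies. The coordinate directions $\log\la_v$, $\zeta_v$, $\zeta_*$ are Lipschitz displacements.

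Set $\e_o=3^{-n}$ and $\e_v=q_v^4$ for $v\ne o$, so that $\rho_v\le C\e_v\le C3^{-n}$. For a large constant $\Gamma$, let $Q_1$ be the box in which the real and imaginary parts of
$$\frac{e^{-i\theta_v}\zeta_v}{\Gamma\e_v}\qquad\mbox{and}\qquad\frac{e^{-i\theta_o}\zeta_*}{\Gamma^2\e_o}$$
lie in $[-1,1]$.

\begin{lemma}\label{multi}
Let $\la$ be balanced, and take first $\Gamma$ and then $n$ large. Then $Q_1$ satisfies the condition of Lemma \ref{box}. Moreover, for $\zeta\in Q_1$ and $\nabla_s\Phi=0$,
\begin{equation}\label{model}
2\la_v\partial_{\la_v}\Phi=\mathcal E_v+O(3^{-n}|m_v|).
\end{equation}
\end{lemma}

\begin{proof}
In this proof the implied constants do not depend on $\Gamma$. Let $M_p(v)=\sum(z_j-z_v)^p$, summed over the $3D_v$ centres descending from $v$. Then $M_1=0$ and $|M_p(v)|\le3D_v|2\la_v|^p$. The binomial formula, \eqref{scales} and induction from the leaves give
\begin{equation}\label{mom}
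M_p(v)=3D_v\la_v^p\big(\mathbf 1_{p=3}+O(|\zeta_v|+\rho_v)\big),\qquad2\le p\le5 .
\end{equation}
Fix $v$. Let $\log\la_v$ and $\zeta_v$ vary in discs of a small fixed radius, with the other variables frozen. Only two parts of $W$ change.

The first part is the interaction between different children of $v$. Expand it in their moments, and use \eqref{sums} with $q=5$ together with $q_{vi}^6\asymp\rho_v^2$. We get
$$W^{\rm in}=T_v\big(h(\zeta_v)+O(\rho_v|\zeta_v|+\Gamma\rho_v^2)\big)+\iota\sum_im_{vi},$$
where the last sum is absent at a leaf, and
$$h(\zeta)=-\frac13\sum_l\frac{\omega^{-2l}}{(1-\zeta\omega^l)^2}=-3\zeta^2+O(\zeta^5).$$

The second part is the interaction of the descendants of $v$ with all other centres. For $v\ne o$ it equals $\sum c_pM_p(v)$, where $c_p$ are the Taylor coefficients at $z_v$ of the sum of $(z-z_l)^{-2}$ over those other centres. Summing geometric series over the ancestors of $v$, we get $|c_p|\le C^{p+1}D_v|\la_{v'}|^{-2-p}$. By \eqref{sums} we also get $3D_vc_3\la_v^3=\iota m_v(1+O(\Gamma3^{-n}))$. So by \eqref{mom},
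$$W^{\rm out}=\mbox{const}+\iota m_v\big(1+O(\Gamma3^{-n})\big)+T_v\,O(\e_v|\zeta_v|+\e_v^2).$$
For $v=o$, with $\zeta_*$ also in a fixed disc, we have instead
$$W^{\rm out}=D_o\la_o^{-2}\big(G(\xi_*+\zeta_*)+O(|\zeta_o|+\e_o)\big).$$

All these functions are holomorphic, and $\e_v^2|T_v|\le C3^{-n}|m_v|$. Cauchy's estimates give, on $Q_1$,
\begin{gather*}
\partial_{\zeta_v}W=-6T_v(\zeta_v+O(\e_v)),\qquad\partial_{\zeta_*}W=D_o\la_o^{-2}G''(\xi_*)(\zeta_*+O(\Gamma\e_o)),\\
\la_v\partial_{\la_v}\Big(\iota W-\sum_um_u\Big)=O(\Gamma^23^{-n}|m_v|).
\end{gather*}
At a leaf, the derivatives of $F$ in $\log\la_v$ and $\zeta_v$ are $O(|m_v|)=O(\e_v|T_v|)$. The error $L^{-4-\gamma}$ in Proposition \ref{force} is smaller than every $3^{-n}|m_v|$. So the first line gives the signs on the faces of $Q_1$, and the second gives \eqref{model}.
\end{proof}

It remains to find boxes for $\la$. Let $\alpha_o=\arg(-m_o)$, and $\alpha_v=\arg m_v$ for $v\ne o$. These depend only on the angles $\theta$.

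\begin{lemma}\label{radii}
Suppose that all $\cos\alpha_v$, and all $f(\theta_v)$ at the leaves, are at least $c_0>0$. Then the equations $\Re\mathcal E_v=0$ have a solution $r^*(\theta)$ which is smooth in $\theta$ and balanced, with constants depending on $c_0$.
\end{lemma}

\begin{proof}
Let $v$ have height $j=n-1-|v|$. Consider the part of the model function made of the monomials of the strict descendants of $v$ and the leaf terms of its subtree. Minimize it over the radii of the strict descendants. By induction the minimum is $B_v|\la_v|^{-\beta_j}$. Here $\beta_0=4$ and $B_v=f(\theta_v)$ at a leaf. For $j\ge1$, with $\beta=\beta_{j-1}$,
\begin{equation}\label{rec}
\beta_j=\frac{5\beta}{\beta+3}\in(2,4),\qquad B_v=C_j\sum_iB_{vi}^{\frac3{\beta+3}}(\cos\alpha_{vi})^{\frac\beta{\beta+3}}.
\end{equation}
The constant $C_j$ depends only on $j$. At the minimum, the three numbers $\Re m_{vi}$ are proportional to the three terms of this sum. Since $\Re m_o<0$ and $\beta_{n-1}>2$, the function $\Re m_o+B_o|\la_o|^{-\beta_{n-1}}$ has a unique minimum in $|\la_o|$. This defines $r^*$.

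Since $3/(\beta+3)\le3/5$, the oscillation of $\log B_v$ at height $j$ is at most $\frac35$ of that at height $j-1$, plus a constant. So it is bounded, and siblings have comparable $\Re m$. The equations $\Re\mathcal E_v=0$ now show that $\la$ is balanced.
\end{proof}

\subsection{The case $a>b$}
Here $f>0$, and $|\arg(4f+if')|\le\bar\alpha$ for some $\bar\alpha<\pi/2$. Fix $\alpha^*\in(\bar\alpha,\pi/2)$. The $\alpha_v$ are affine coordinates for the angles. Let
$$Q_3=\{|\alpha_v|\le\alpha^*\},\qquad Q_2=\{|r_v-r_v^*(\theta)|\le tb_{|v|}\},$$
where $t=(2/5)^n$ and $b_j=2^{n+1}-2^j$. Since $tb_j\to0$, all these configurations are balanced.

The number $\Re\mathcal E_v$ is a difference of two positive terms, which are equal at $r^*$. On the face $r_v-r_v^*=tb_j$, where $j=|v|$, the logarithm of their ratio is at least $t$ times
$$3(b_0-b_1)=3,\qquad8b_j-5b_{j-1}-3b_{j+1}=2^{j-1},\qquad7b_{n-1}-5b_{n-2}=7\cdot2^{n-2}$$
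at the root, at an intermediate node and at a leaf respectively. So $\Re\mathcal E_v\ge t|m_v|/C$ on this face, and the sign is reversed on the opposite face. As $t\gg3^{-n}$, the condition for $Q_2$ follows from \eqref{model}.

For $Q_3$, fix a node $u$. Sum \eqref{model} over $u$ and its descendants $v$, with weights $(5/3)^{|v|-|u|}$. The monomials telescope. By the equations for $r^*$, the weighted sum of $|m_v|$ over each generation is $O(|m_u|)$. We obtain
$$\sum_v(5/3)^{|v|-|u|}(\partial_{r_v}-i\partial_{\theta_v})\Phi=c_u|m_u|e^{i\alpha_u}-\Sigma_u+O(n3^{-n}|m_u|),$$
where $c_o=2$, $c_u=3$ for $u\ne o$, and $|\arg\Sigma_u|\le\bar\alpha$. If all the radial derivatives vanish, the real part is zero. On the faces $|\alpha_u|=\alpha^*$ the imaginary part then has the sign of $\alpha_u$. This imaginary part is $-3\partial_{\alpha_u}\Phi$ for $u\ne o$, and $2\partial_{\alpha_o}\Phi$ for $u=o$. So Lemma \ref{box} applies.

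\subsection{The case $a\le b$}
We first construct a zero of $\mathcal E$, and then show that it is stable.

\emph{Step 1. Choice of the angles.} On the \emph{spine} $o,0,00,\dots$ take $\la_v$ real with $\alpha_v=0$. For each spine node $v$ which is not a leaf, choose the angles in the subtree of $v1$ so as to maximize its term in \eqref{rec}, with $f$ and the cosines replaced by their positive parts. For $v2$ take the mirror image, obtained by conjugating and exchanging the letters $1$ and $2$.

Whatever the angle of its parent, a subtree can make its term positive. Every subtree of a maximizing subtree is itself maximizing. So all the cosines and all the values of $f$ are positive. Take $r=r^*(\theta)$. Then $\Im\mathcal E_v=0$ off the spine by maximality, and on the spine by symmetry. Thus $\mathcal E=0$.

\emph{Step 2. Bounds.} Every leaf, including the one on the spine, maximizes $f(\theta_v)^3\cos^4\alpha_v$. Let $t_v$ and $\bar t_v$ be the distances of $3\theta_v$ and of $\alpha_v-3\theta_v$ to $\pi\mathbb Z$. The number $\bar t_v$ is determined by the parent. The two factors decrease with $t_v$ and $|\alpha_v|$ respectively, so $t_v+|\alpha_v|=\bar t_v\le\pi/2$. From $\mathcal E_v=0$ and $a\le b$,
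$$\tan|\alpha_v|=\frac{3b\sin2t_v}{2(a+b\cos2t_v)}\ge\frac32\tan t_v .$$
Hence $\tan^2t_v\le\frac23$, $f(\theta_v)\ge b/5$ and $\tan|\alpha_v|\le\frac{15}2$. The last bound passes to all nodes, because $\mathcal E=0$. So the configuration is balanced. At the leaves we also have
\begin{equation}\label{kap}
\varkappa_v:=-\frac{f''}f-8\ge\frac{36\cos2t_v}{1+\cos2t_v}-8=10-18\tan^2t_v\ge-2 .
\end{equation}
For three sibling leaves, the values of $\alpha_v-3\theta_v$ are equally spaced modulo $\pi$. The sibling with the smallest $\bar t_v$ has $\bar t_v\le\pi/6$, so $t_v\le\pi/12$ and $\varkappa_v\ge8$. It also has the largest value of $F_v:=|\la_v|^{-4}f(\theta_v)=\frac34\Re m_v$.

We need the sharper estimate
\begin{equation}\label{five}
|m_v|\asymp5^{-|v|}|m_o| .
\end{equation}
At height $j\ge1$, consider the maximum of $B_v$ over the angles of the strict descendants, as a function of $\theta_v$. Let $[B_j^-,B_j^+]$ be the smallest interval containing its range and the value of $B_v$ on the spine. A node can always choose $\alpha=0$, and the spine does so. Hence every term in \eqref{rec} at height $j+1$ lies between $(B_j^\mp)^{3/(\beta_j+3)}$. It follows that $\log(B_j^+/B_j^-)\le C(3/5)^j$. So $\Re m_{vi}=\frac15\Re m_v\exp O((3/5)^j)$ for $v\ne o$ of height $j$, and \eqref{five} follows.

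\emph{Step 3. The box.} Replace $\la_v$ by $\la_ve^{\delta_v}$, keeping the notation $m_v$, $F_v$ for the values at $\delta=0$. Set
$$\|\delta\|^2=\sum_{v\ne o}5^{-|v|}|\delta_v-\delta_{v'}|^2+\sum_{\rm leaves}5^{-|v|}|\delta_v|^2 .$$
Summing increments along a path to a leaf gives the first of the estimates
\begin{equation}\label{sob}
\|\delta\|_\infty\le C5^{n/2}\|\delta\|,\qquad\sum_v5^{-|v|}|\delta_v|\le C(5/3)^{n/2}\|\delta\| .
\end{equation}
For the second, the Cauchy-Schwarz inequality bounds the average increment in generation $j$ by $(5/3)^{j/2}\|\delta\|$, and likewise the average of $|\delta_v|$ over the leaves. So the average of $|\delta_v|$ over any generation is at most $C(5/3)^{n/2}\|\delta\|$.

At an intermediate node,
$$e^{2\delta_v}\mathcal E_v=3m_v(e^{5(\delta_v-\delta_{v'})}-1)-5\sum_im_{vi}(e^{3(\delta_{vi}-\delta_v)}-1).$$
At the root the first term is absent. At a leaf the second term is replaced by
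$$|\la_v|^{-4}\big[2(4f+if')\bar\delta_v-(4f'+if'')\Im\delta_v+O(|\delta_v|^2)\big].$$
Let $\mathcal Y_v=e^{2\delta_v}\bar\delta_v$. For small $\|\delta\|_\infty$, summation by parts gives
\begin{align*}
\Re\sum\mathcal E_v\mathcal Y_v={}&15\sum_{v\ne o}\Re m_v\,|\delta_v-\delta_{v'}|^2+\sum_{\rm leaves}F_v\big(8(\Re\delta_v)^2+\varkappa_v(\Im\delta_v)^2\big)\\
&+O\big(|m_o|\,\|\delta\|_\infty\|\delta\|^2\big).
\end{align*}
The quadratic form here is at least $|m_o|\|\delta\|^2/C$. To see this, note that $15\Re m_v=20F_v$ at a leaf, and that
$$19(x-y)^2+\varkappa x^2\ge\frac{19\varkappa}{19+\varkappa}\,y^2,\qquad\frac{19\cdot8}{27}-2\cdot\frac{19\cdot2}{17}>1 .$$
By \eqref{kap}, the sibling with $\varkappa_v\ge8$ therefore outweighs the other two. Now \eqref{model}, \eqref{five} and \eqref{sob} show that the derivative of $\Phi$ along $\mathcal Y$ is at least
$$|m_o|\,\|\delta\|\big(C^{-1}\|\delta\|-C\|\delta\|_\infty\|\delta\|-C(5/27)^{n/2}\big).$$
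Take $R=(5/26)^{n/2}$ and $Q_2=\{\|\Re\delta\|\le R\}\times\{\|\Im\delta\|\le R\}$. On $Q_2$ we have $\|\delta\|_\infty\le C(25/26)^{n/2}$. So the configurations are balanced, and the derivative is positive on $\partial Q_2$. Since $\|\mathcal Y-\bar\delta\|\le C\|\delta\|_\infty\|\delta\|$, the vector $\mathcal Y$ points outward on the first ball and inward on the second. So Lemma \ref{box} applies.

\begin{proof}[Proof of Theorem \ref{glue}]
In both cases $\Phi$ has a critical point, and Proposition \ref{exp} gives a wave $w$. Since $|s_j|\le L^{-\gamma}$, we have
$$\Big\|w-\sum w_*(\cdot-\tilde z_j)\Big\|=O^*(L^{-\gamma}),\qquad L\to\infty.$$
The energy and the $L^2$ function $1-|\psi|^2$ are polynomials in $w$. With Lemma \ref{dec}, this gives the energy and $L^2$ statements in \eqref{copies}. Solutions of \eqref{TW} are uniformly bounded \cite{Fa}, hence uniformly Lipschitz, and the $L^\infty$ statement follows.
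\end{proof}

\section{The building blocks and proof of Theorem \ref{main}}

\subsection{Transonic speeds}
We need to know that the wave modelled on the lump is nondegenerate, and that it is differentiable in the speed up to $c=\sqrt2$. For this purpose we construct it by a method different from that of \cite{LWWY}, using Fourier multipliers of the type introduced in \cite{BGS0}.

\begin{proposition}\label{trans}
For all $c<\sqrt2$ close to $\sqrt2$ there is a nondegenerate wave $\psi_c$ without zeros, which satisfies \eqref{NR} and converges to the lump as in Theorem \ref{main}.
\end{proposition}

\begin{proof}
Let $\tau=2-c^2$ and $\psi=\exp(\tau S+i\sqrt\tau\,\Theta)(\sqrt\tau x,\tau y)$. Put $\Delta_\tau=\partial_x^2+\tau\partial_y^2$ and $R=\tau^{-2}(e^{2\tau S}-1-2\tau S)$. Then \eqref{TW} becomes
$$(\tau\Delta_\tau-2)S-c\Theta_x=\tau F_0,\qquad\Delta_\tau\Theta+cS_x=\tau(\partial_xF_1+\tau\partial_yF_2),$$
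where
\begin{gather*}
F_0=\Theta_x^2+R+\tau(\Theta_y^2-S_x^2)-\tau^2S_y^2,\\
F_1=-(2S+\tau R)\Theta_x-\tfrac c2R,\qquad F_2=-(2S+\tau R)\Theta_y .
\end{gather*}
Set $\sigma=\xi_1^2+\tau\xi_2^2$, $Q=\sigma^2+\xi_1^2+2\xi_2^2$ and $G=\xi_1\widehat F_1+\tau\xi_2\widehat F_2$. Solving the linear system gives
\begin{equation}\label{mult}
\widehat S=-\frac{\sigma\widehat F_0+c\xi_1G}Q,\qquad\widehat{\nabla\Theta}=\xi\,\frac{c\xi_1\widehat F_0+(2+\tau\sigma)G}Q .
\end{equation}
We thus have a fixed point problem $F=\mathcal T_\tau(F)$ in $(H^q)^3$, $q\ge2$, which also makes sense at $\tau=0$.

The multipliers giving $S$, $\nabla S$ and $\nabla\Theta$ are bounded uniformly for $0\le\tau\le1$, and their $\tau$-derivatives are $O(\langle\xi\rangle^2)$. For $S$ and $\nabla\Theta$ these derivatives are also $O(\tau^{-1/2})$, since $\sqrt\tau|\xi_1\xi_2|\le\sigma$. Moreover $\nabla S$ enters $F$ only with a factor $\tau$. So $\mathcal T_\tau\to\mathcal T_0$ in $C^1$ on bounded sets.

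At $\tau=0$ the system reduces to $\Theta_x=-\sqrt2S$ and the KP-I equation
$$S_{xxxx}-S_{xx}-2S_{yy}=6(S^2)_{xx}.$$
It is solved by the lump $S_0=-\partial_x^2\log(x^2+y^2/2+3)$. At the corresponding fixed point, $D\mathcal T_0$ is compact, because its multipliers and its coefficients vanish at infinity. By \cite[Theorem 1]{LW1}, every smooth decaying solution of the KP-I equation linearized at $S_0$ is a combination of $\partial_xS_0$ and $\partial_yS_0$. Elements of $\ker(1-D\mathcal T_0)$ are smooth, and are determined by their variation of $S$. So this kernel consists of the translations.

In particular $1-D\mathcal T_0$ is invertible on the class where $F_0,F_1$ are even and $F_2$ is odd in each variable. The contraction principle gives solutions $F_\tau$, $0\le\tau\le\tau_0$, which are continuous in $\tau$ with values in $H^4$. Then $\partial_\tau\mathcal T_\tau(F_\tau)$ is continuous with values in $H^2$. Hence $F_\tau$ is $C^1$ on $[0,\tau_0]$ with values in $H^2$. This gives $\psi_c$ and its convergence to the lump.

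For small $\tau$, the kernel of $1-D\mathcal T_\tau$ on the whole of $(H^2)^3$ has dimension at most $2$. An element $v\in\ker\I_k''$ gives a solution $\dot\psi$ of the linearized equation, and so an element of that kernel. If the latter is zero, \eqref{mult} shows that $\dot\psi$ is a real multiple of $i\psi$. Then $v\in X$ is tangent to the gauge orbit, so $v=0$. Thus $\psi_c$ is nondegenerate.

The family $\psi_c$ is continuous in $Y$, so locally it is the branch of Section 2. Both $E/\sqrt\tau$ and $P/\sqrt\tau$ are smooth functions of $(\tau,S,\nabla S,\nabla\Theta)\in[0,\tau_0]\times(H^2)^5$. By \eqref{nu}, $\nu$ is therefore a $C^1$ function of $\kappa$ up to the endpoint $1/\sqrt3$. If $\nu\ne1$ for all small $\tau>0$, then \eqref{NR} holds. Otherwise $\nu=1$ along a sequence tending to the endpoint. Then $\nu=1$ and $\nu'=0$ at the endpoint, so $(\kappa^2\nu)'\to2/\sqrt3$ and \eqref{NR} holds again.
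\end{proof}

\subsection{Small speeds}
\begin{proposition}\label{small}
For all small $c>0$ the vortex pair is nondegenerate and satisfies \eqref{NR}.
\end{proposition}

\begin{proof}
We use \cite[Proposition 1.2 and Corollary 1.6]{CP}. The vortex pair $\psi_c$ has $P=(2\pi+o(1))/c$. Moreover, every solution $\dot\psi$ of the linearized equation with
$$\int|\nabla\dot\psi|^2+\big|1-|\psi_c|^2\big||\dot\psi|^2+\langle\psi_c,\dot\psi\rangle^2<\infty$$
is a combination of $\partial_x\psi_c$ and $\partial_y\psi_c$. The first fact gives $\nu>1$. For the reduction constructed in Section 2.2, an element of $\ker\I_k''$ is a combination of translations and of the components of $\nabla_sw(0)$. By Lemma \ref{dec}, the corresponding $\dot\psi$, normalized to vanish at infinity, satisfies the above condition. As before, $\dot\psi$ determines the element. So the kernel has dimension $2$.
\end{proof}

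\subsection{Almost every speed}
No nondegeneracy is available in the middle range. We argue by contradiction, and call $c$ a \emph{finite speed} if it carries only finitely many distinct waves. The next lemma is a version of the classical argument for generic equisingularity.

\begin{lemma}\label{gen}
At almost every finite speed there is a $K$ for which every wave has a reduction which is regular and satisfies \eqref{NR}.
\end{lemma}

\begin{proof}
By separability, countably many reductions suffice to write every admissible wave, for every $K$ and $k$, as a translate of some $w(s,k)$. We may assume that each $\phi$ is analytic near a compact rectangle, and that the relevant $(s,k)$ lie in its interior. Fix one such $\phi$. We use cell decomposition, definable choice and the \L ojasiewicz inequality for subanalytic sets \cite{DM}.

Off a closed null set of values of $k$, the isolated critical points of $\phi(\cdot,k)$ form locally finitely many analytic graphs $s(k)$, and their distance to the other critical points is continuous. Near such a graph, the \L ojasiewicz inequality bounds the first term in \eqref{reg}.

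For the second term, choose subanalytically a point $\sigma(k,t)$ which maximizes $|\nabla_k\phi-\nabla\Pi|$ on the part of $\{s:|\nabla_s\phi|\le t\}$ near $s(k)$. By the Puiseux theorem with parameters \cite{Pa}, for almost every $k_0$ there is an integer $q$ such that $\tilde\sigma(k,t)=\sigma(k,t^q)$ extends analytically to a neighbourhood of $(k_0,0)$. The function $G=\phi(\tilde\sigma,k)-\Pi(k)$ vanishes at $t=0$, and $\partial_tG=O(t^q)$. So $G$ is divisible by $t^{q+1}$, and
$$\nabla_k\phi-\nabla\Pi=\nabla_kG-\nabla_s\phi\cdot\nabla_k\tilde\sigma=O(t^q).$$
This proves \eqref{reg} near $k_0$. If \eqref{NR} fails, then $\nu=1$ and $\nu'=-2/\kappa\ne0$. Along a graph this happens only at isolated values of $|k|$.

Thus, for almost every $k\in\R^2$, all isolated critical points of all our functions $\phi(\cdot,k)$ have the required properties. Almost every circle $|k|=\kappa$ contains such a $k$, and we rotate it to $(\kappa,0)$.

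It remains to see that at a finite speed every critical point $s$ is isolated. Suppose that $s_j\to s$ are critical. For large $j$, the wave $w(s_j)$ is gauge equivalent to $w(s)(\cdot-\x_j)$, with $\x_j\to0$. By the local uniqueness of the gauge, the two are equal. The first two components of $\Lambda=0$ force $\x_j=0$, and then $s_j=s$.
\end{proof}

To find an essential wave we use a mountain pass argument, in the spirit of \cite{Ho,BR}. Fix a finite speed as in Lemma \ref{gen}. By \eqref{II} we may rescale and regard $Y$ as the space of $\psi=e^{i\varphi}(1+g)$, with the functional $I_c$. We suppress the factor $\varrho^2$.

For $\psi\in Y$, let $\mathcal G(\psi)=(g_\psi,\chi_\psi)$ be the gradient at $0$ of the polynomial
$$Y\ni(g,\chi)\mapsto I_c(e^{i\chi}(\psi+g)).$$
The nonconstant coefficients of this polynomial are bounded in terms of $E(\psi)$, and $\mathcal G$ is continuous once the constant phase is normalized. Hence, for $E(\psi)\le M$ and $0\le t\le t_0(M)$, the point $\mathcal D_t\psi=e^{-it\chi_\psi}(\psi-tg_\psi)$ satisfies
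\begin{equation}\label{desc}
I_c(\mathcal D_t\psi)\le I_c(\psi)-\tfrac t2\|\mathcal G(\psi)\|^2,\qquad\|\mathcal G(\mathcal D_t\psi)\|\le C\|\mathcal G(\psi)\| .
\end{equation}

Given a list $w^1,\dots,w^N$ of waves, we say that $\psi$ is \emph{$r$-close to the list} if it is gauge equivalent to a point of $X$ within distance $r$ of some $\sum w^j(\cdot-\x_j)$ with $|\x_i-\x_j|\ge1/r$. Only finitely many lists have total energy at most $M$. Taking local limits shows that, for small $r$, the sets of points $r$-close to two different such lists have disjoint closures.

\begin{lemma}\label{PS}
Given $M$ and $r$, there is $\e>0$ such that every $\psi$ with $E(\psi)\le M$ and $\|\mathcal G(\psi)\|\le\e$ is $r$-close to a list, possibly empty, of total energy at most $M$.
\end{lemma}

\begin{proof}
Let $E(\psi_n)\le M$ and $\mathcal G(\psi_n)\to0$. We are free to change $\psi_n$ by $o(1)$ in $H^1$. After subtracting $(1-\Delta)^{-1}I_c'(\psi_n)$, the functions $\psi_n$ are bounded in $H^2$ on all unit discs.

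Fix a small $\delta>0$. The set $\{||\psi_n|-1|>\delta\}$ is then covered by a bounded number of unit discs. Along a subsequence it stays at bounded distance from finitely many of its points $\x_n^j$, whose mutual distances diverge. After bounded shifts of these points, $\psi_n$ converges around them to waves $w^j$, up to phases, locally in $H^1$ and locally uniformly. Let $\Psi_n$ be the function represented by $\sum w^j(\cdot-\x_n^j)$.

After another small change, $\psi_n$ is a constant phase times $\Psi_n$ on each disc $B(\x_n^j,R_n)$, where $R_n\to\infty$ slowly. So $\psi_n=\Psi_n(1+a_n)e^{i\theta_n}$ on the whole plane. Here $|a_n|\le2\delta$, and $(a_n,\nabla\theta_n)$ is bounded in $H^1\times L^2$ and vanishes on the discs.

Let $\chi_n$ be a mollification of $\theta_n$ at unit scale. The variation $(\frac{a_n}{1+a_n}+i\theta_n)\psi_n$ has the form $g_n+i\chi_n\psi_n$, with $(g_n,\chi_n)$ bounded in $Y$. Outside the discs $\Psi_n$ has energy $o(1)$. Testing $\mathcal G(\psi_n)$ with this variation gives
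$$o(1)=\int|\nabla a_n|^2+2a_n^2+|\nabla\theta_n|^2+2ca_n\partial_x\theta_n+O(\delta)(a_n^2+|\nabla\theta_n|^2).$$
Since $c<\sqrt2$, we get $(a_n,\nabla\theta_n)\to0$. Then $\theta_n-\chi_n\to0$ in $H^1$ and $\nabla\chi_n\to0$ in $H^2$. So $\psi_n$ is represented in $Y$ by $\sum w^j(\cdot-\x_n^j)+o(1)$. A small gauge transformation moves this point into $X$.
\end{proof}

\begin{lemma}\label{conn}
Consider a nonempty list of waves, none of them essential, with total action $\Upsilon$. For small $r$, all the points of $\{I_c<\Upsilon\}$ which are $r$-close to the list lie in one path component of $\{I_c<\Upsilon\}$.
\end{lemma}

\begin{proof}
Gauge orbits are connected, so we may take such a point $w$ in $X$. By the implicit function theorem we can choose $(z,s)$ with all $\Lambda_j=0$, so that $\J(w)=I_c(w)$. As $I_c\le\J$ always, it suffices to construct paths of $(z,s,w)$ in $\{\J<\Upsilon\}$. Along any path of parameters, the Morse lemma gives coordinates on a ball of fixed size in which
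$$\J=\Phi(z,s)+\|v^+\|^2-\|v^-\|^2,$$
with $v^-$ in a finite dimensional space. We first contract $v^+$ to $0$.

Let $y=(s,v^-)$ and $\mathsf f(y)=\sum(\phi_j(s_j)-\phi_j(0))-\|v^-\|^2$. This function is analytic and has an isolated critical point at $0$. By the K\"unneth formula \cite{Ch}, its critical groups in degrees $0$ and $1$ vanish. So for small $r_1$, the set $\{\mathsf f<0\}\cap B_{r_1}$ is nonempty and connected. Fix a point $y_0$ in it. The points of any compact subset of this set can be joined to $y_0$ inside it, below a fixed negative level of $\mathsf f$.

Every $y$ near $0$ can be joined to $y_0$ in $B_{r_1}$ without exceeding $\mathsf f(y)$. Indeed, the descending gradient flow from $y$ either reaches $\partial B_{r_1/2}$ below a fixed negative level, or converges to $0$. In the second case we continue along an arc from $0$ on which $\mathsf f<0$. This settles the case $N=1$.

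Let $N\ge2$ and $L=|z_1-z_2|$. The dipole sum in \eqref{Phi} is the real part of a holomorphic function whose derivative $\partial_{z_1}\partial_{z_2}$ has modulus $\asymp L^{-4}$. By Lemma \ref{diff}, there is a displacement of $z_1,z_2$ of size $L$ along which $\partial_t^2\Phi\le-c_0L^{-2}$ for $|t|\le c_0$. The constant $c_0>0$ is independent of $r_1$. Moving in the direction in which $\partial_t\Phi\le0$, we lower $\J$ monotonically by at least $c_0^3L^{-2}/2$.

Now move $y$ to $y_0$ as above. By \eqref{Phi}, $\J-\mathsf f$ changes by $O(r_1L^{-2})+O^*(L^{-4})$. So $\J$ stays below $\Upsilon$ if $r_1$ was chosen small. At $y_0$ we have $\J<\Upsilon$ for all widely separated centres. We move the centres to a fixed reference position. In the reference coordinates we arrive in the compact set $\{\mathsf f\le\mathsf f(y_0),\ |y|\le|y_0|\}$. Its points are joined to $y_0$ below a fixed negative level of $\mathsf f$, hence within $\{\J<\Upsilon\}$.
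\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For speeds near $\sqrt2$ or $0$, combine Theorem \ref{glue} with Propositions \ref{trans} and \ref{small}. It remains to show that the finite speeds form a null set.

Let $\Upsilon(c)$ be the infimum of $\max I_c$ over the paths in $Y$ from the constant $1$ to $\{I_c<0\}$. The latter set is nonempty by \cite[Proposition 3.1]{BR}. By \cite{BGS}, the least energy at momentum $p$ is $(\sqrt2+o(1))p$ as $p\to0^+$, and this lower bound extends to $Y$ by density. So there is a small $p_0>0$ such that $I_c\ge0$ on $\{P\le p_0\}$ and $\inf_{P=p_0}I_c>0$. Hence $0<\Upsilon(c)<\infty$.

We use Struwe's monotonicity argument \cite{Str}, as in \cite{BR}. Since $I_c/c=E/c-P$, the function $\Upsilon(c)/c$ is nonincreasing, and so is differentiable almost everywhere. Suppose $c$ is a finite speed at which it is differentiable and Lemma \ref{gen} holds. Take almost optimal paths at speeds $c'\uparrow c$. We obtain a constant $M$ such that, for arbitrarily small $\eta>0$, there is a competing path $\mathsf p$ along which
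\begin{equation}\label{mono}
I_c\le\Upsilon(c)+\eta(M-1-E).
\end{equation}

Assume that no wave of speed $c$ is essential. Let $\tilde{\mathsf p}=\mathcal D_t\mathsf p$, where $t$ is a continuous function of $E(\mathsf p)$ which equals $t_0(M+1)$ for $E\le M$ and vanishes for $E\ge M+1$. Choose $r$, then $\e$, then $\eta$ small. By \eqref{desc} and \eqref{mono}, $I_c(\tilde{\mathsf p})<\Upsilon(c)$ outside the open set of times
$$\mathcal O=\{E(\mathsf p)<M,\ \|\mathcal G(\mathsf p)\|<\e\}.$$
The compact set $\{I_c(\tilde{\mathsf p})\ge\Upsilon(c)\}$ meets finitely many components of $\mathcal O$. By Lemma \ref{PS} and connectedness, on the closure of each of them $\tilde{\mathsf p}$ is $r$-close to one fixed list. There are finitely many possible lists, so the total action of this list is exactly $\Upsilon(c)$. In particular the list is nonempty, and the component contains neither end of the path.

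At the two endpoints of the component we have $I_c(\tilde{\mathsf p})<\Upsilon(c)$. By Lemma \ref{conn} they can be joined within $\{I_c<\Upsilon(c)\}$. After these finitely many replacements we have a competing path with $\max I_c<\Upsilon(c)$, which is impossible.

So some wave of speed $c$ is essential. By Lemma \ref{gen} it satisfies the hypotheses of Theorem \ref{glue}. We obtain waves of speed $c$ with arbitrarily large energy, which contradicts the assumption that $c$ is a finite speed. This completes the proof.
\end{proof}

\end{document}
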